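\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cW}{\mathcal W}
\newcommand{\fh}{\mathfrak h}

\title{Milnor--Wood inequalities from $L^2$-signatures and Hodge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the Euler number of a flat oriented vector bundle $\xi$ of rank $2n$ over any closed oriented $2n$-manifold $M$ by $4^{-n}\binom{2n}{n}$ times the middle $L^2$-Betti number of a suitable covering. The generalized Chern conjecture follows for all manifolds with sofic fundamental group that satisfy Singer's conjecture. In particular, closed real or complex hyperbolic manifolds of even dimension have no affine structure. For smooth projective varieties with nef cotangent bundle we prove the optimal inequality $|\chi(\xi)|\le 2^{-n}|\chi(M)|$, which Bucher and Gelander obtained for local products of hyperbolic planes. We deduce the same inequality for all closed locally symmetric manifolds of noncompact type without real hyperbolic factors of dimension at least $4$.

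\medskip
\noindent\textbf{Résumé.} Nous majorons le nombre d'Euler d'un fibré plat orienté à l'aide d'un nombre de Betti $L^2$ de la base. Il en résulte que les variétés hyperboliques fermées de dimension paire, réelles ou complexes, n'ont pas de structure affine. Pour les variétés projectives à fibré cotangent nef, nous obtenons la constante optimale.
\end{abstract}

\section*{Version française abrégée}

Soit $\xi$ un fibré plat orienté de rang $2n$ sur une variété fermée orientée $M$ de dimension $2n$. Si l'holonomie de $\xi$ se factorise par le groupe, supposé sofique, d'un revêtement galoisien $\overline M$, alors
\[
|\chi(\xi)|\le 4^{-n}\tbinom{2n}{n}\,b_n^{(2)}(\overline M).
\]
La preuve utilise la signature à coefficients dans $\Lambda^n\xi$. La conjecture de Chern généralisée en découle pour les variétés à groupe fondamental sofique qui vérifient la conjecture de Singer.

Si $M$ est une variété projective lisse à fibré cotangent nef, la théorie de Hodge donne l'inégalité optimale $|\chi(\xi)|\le2^{-n}|\chi(M)|$. Celle-ci s'étend aux variétés localement symétriques de type non compact sans facteur hyperbolique réel de dimension $\ge4$.

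\section{Historical introduction}

Milnor \cite{Mi} proved that the Euler number of a flat oriented plane bundle over a closed hyperbolic surface $\Sigma$ is at most $\frac12|\chi(\Sigma)|$ in absolute value, and Wood \cite{Wo} treated circle bundles. In any dimension, an inequality $|\chi(\xi)|\le c\,|\chi(M)|$ with $c<1$, valid for flat bundles $\xi$ of rank $\dim M$, shows that $TM$ cannot be flat unless $\chi(M)=0$. Chern's conjecture asserts that closed affine manifolds have zero Euler characteristic. It is known for complete structures \cite{KS} and for structures with a parallel volume form \cite{Kl}. The \emph{generalized Chern conjecture} asserts the same for closed aspherical manifolds with flat tangent bundle. Asphericity cannot be dropped \cite{Sm}.

In higher dimensions the main tool has been bounded cohomology. Work of Sullivan, Smillie, Gromov and Ivanov--Turaev gives $|\chi(\xi)|\le 4^{-n}\|M\|$ in dimension $2n$, where $\|M\|$ is the simplicial volume \cite{Gr82,IT}. The factor $4^{-n}$ is exactly the norm of the Euler class \cite{BM}. For real hyperbolic manifolds the resulting constant $c$ exceeds $1$ as soon as $n>1$; see \cite{BG11}. Bucher and Gelander \cite{BG08,BG11} found the sharp constant $c=2^{-n}$ for manifolds locally isometric to a product of $n$ hyperbolic planes. They later showed that the best constant is multiplicative under products \cite{BG13}. To our knowledge, no constant $c<1$ was known for real or complex hyperbolic manifolds of even real dimension at least $4$.

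We use two other methods. The first is the signature with coefficients in a flat indefinite Hermitian bundle, due to Lusztig \cite{Lu} and Meyer \cite{Me}. Over surfaces it gives a well-known proof of Milnor's inequality, and Gromov \cite{Gr96} used it to bound from below the complexity of manifolds mapping to products of surfaces. We apply it to $\Lambda^n\xi$, and remove the coefficients by a theorem of Boschheidgen and Jaikin-Zapirain \cite{BJ}. The second method is Simpson's deformation of flat bundles to variations of Hodge structure \cite{Si92}. Higgs bundles are a familiar source of Milnor--Wood inequalities in degree two \cite{KM,BCGT}, and we use them in top degree. The positivity of cones in nef bundles, on which our last step relies, was used in a related way to determine the sign of $\chi(M)$; see \cite{DPS,DW}.

\section{Statement of results}

Manifolds are smooth, closed and connected. They are oriented, which for our inequalities can be arranged by passing to a double cover. We write $\chi(\xi)=\langle\varepsilon(\xi),[M]\rangle$, where $\varepsilon(\xi)$ is the real Euler class, and put
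\[
\kappa_n=\frac1{4^n}\binom{2n}{n}.
\]
Thus $\kappa_1=\frac12$, $\kappa_2=\frac38$, and $\kappa_n$ decreases to $0$. The $L^2$-Betti numbers of a regular covering are taken with respect to its deck group \cite{Lueck}.

\begin{theorem}\label{thm:L2}
Let $M$ be a manifold of dimension $2n$ and $\xi$ a flat $\GL^+(2n,\R)$-bundle over $M$. Let $\overline M\to M$ be a regular covering with sofic deck group $Q$, such that the holonomy of $\xi$ factors through $Q$. Then
\[
|\chi(\xi)|\le\kappa_n\, b_n^{(2)}(\overline M).
\]
\end{theorem}

One may always take for $Q$ the holonomy group, which is residually finite and hence sofic. If $\pi_1(M)$ is sofic, one may take the universal cover $\widetilde M$. Singer's conjecture predicts that $b_k^{(2)}(\widetilde M)=0$ for $k\ne n$ when $M$ is aspherical. This vanishing implies $b_n^{(2)}(\widetilde M)=|\chi(M)|$. Since $\kappa_n<1$, we obtain:

\begin{corollary}\label{cor}
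Let $M$ be a $2n$-manifold with sofic fundamental group and $b_k^{(2)}(\widetilde M)=0$ for all $k\neq n$. Then every flat $\GL^+(2n,\R)$-bundle $\xi$ over $M$ satisfies $|\chi(\xi)|\le\kappa_n|\chi(M)|$. If $\chi(M)\ne0$, then $TM$ is not flat, and $M$ has no affine structure.
\end{corollary}

The hypotheses hold for all locally symmetric manifolds of noncompact type, by Borel's theorem \cite[Theorem 5.12]{Lueck}. They also hold for K\"ahler hyperbolic manifolds with sofic fundamental group \cite{Gr91}. In particular, \emph{no closed real or complex hyperbolic manifold of even dimension has a flat tangent bundle}. The recent preprint \cite{OA} proves Singer's conjecture in dimension four. Granting it, the generalized Chern conjecture holds for every aspherical $4$-manifold with sofic fundamental group. Nothing below depends on \cite{OA}.

In the algebraic setting we reach the optimal constant, with no assumption on the fundamental group.

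\begin{theorem}\label{thm:nef}
Let $M$ be a smooth complex projective variety of complex dimension $n$ whose cotangent bundle is nef. Then every flat $\GL^+(2n,\R)$-bundle $\xi$ over $M$ satisfies
\[
|\chi(\xi)|\le\frac1{2^n}|\chi(M)|.
\]
\end{theorem}

Equality holds for a product of Milnor's extremal bundles over $n$ hyperbolic surfaces. The theorem applies to compact Hermitian locally symmetric manifolds of noncompact type, such as ball quotients, and to all their smooth subvarieties. It therefore contains the inequality of \cite{BG08,BG11}. Combining the two theorems with superrigidity gives the following.

\begin{theorem}\label{thm:sym}
Let $M$ be a locally symmetric manifold of noncompact type and dimension $2n$, and let $N_1\times\dots\times N_k$ be a finite cover of $M$ with irreducible factors. Put
\[
m_i=\begin{cases}
2^{-d}&\text{if $N_i$ is locally Hermitian of real dimension $2d$,}\\
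\kappa_d&\text{if $N_i$ is real hyperbolic of dimension $2d\ge4$,}\\
0&\text{otherwise.}
\end{cases}
\]
Then $|\chi(\xi)|\le m_1\cdots m_k\,|\chi(M)|$ for every flat $\GL^+(2n,\R)$-bundle $\xi$ over $M$. In particular $|\chi(\xi)|\le2^{-n}|\chi(M)|$, unless some $N_i$ is real hyperbolic of dimension at least $4$.
\end{theorem}

Two questions remain open. First, the best constant in Theorem \ref{thm:L2} lies between $2^{-n}$ and $\kappa_n$. For $n\ge2$ we do not know whether $2^{-n}$ is valid in general, or even for real hyperbolic manifolds. Second, we cannot remove soficity, which enters only through \cite{BJ}.

\section{The proof of Theorem \ref{thm:L2}}

Let $\rho$ be the holonomy. Multiplying it by $(\det\rho)^{-1/2n}$ does not change the underlying bundle, so we may assume that $\xi$ has a parallel volume element $\mathrm{vol}$. The flat bundle $V=\Lambda^n\xi\otimes\C$ then carries a parallel nondegenerate Hermitian form $h$, defined by
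\[
h(u,v)\,\mathrm{vol}=i^{n^2}\,u\wedge\bar v .
\]
Choose a Euclidean metric on $\xi$ with volume element $\mathrm{vol}$. Then $h(u,v)=\langle\sigma u,v\rangle$, where $\sigma$ is a self-adjoint involution proportional to the Hodge star of $\xi$. Let $V^\pm$ be its eigenbundles.

We compute $\mathrm{ch}(V^+)-\mathrm{ch}(V^-)$ on a maximal torus of $\mathrm{SO}(2n)$. Let $z_j,\bar z_j\in\C^{2n}$ be weight vectors with weights $\pm x_j$, for $1\le j\le n$. The involution $\sigma$ permutes the lines spanned by the exterior monomials of degree $n$. It fixes exactly the lines whose monomial contains one vector from each pair $\{z_j,\bar z_j\}$. On these lines its sign changes when $z_j$ is replaced by $\bar z_j$, because $z_j\wedge\bar z_j=-\bar z_j\wedge z_j$. Since $\dim M=2n$, it follows that
\begin{equation}\label{eq:ch}
\mathrm{ch}(V^+)-\mathrm{ch}(V^-)=\pm\prod_{j=1}^n(e^{x_j}-e^{-x_j})=\pm2^n\varepsilon(\xi).
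\end{equation}

Fix a Riemannian metric on $M$, and let $\tau_M$ be the involution of $\Lambda^*T^*M\otimes\C$ that defines the signature operator. Following \cite{Lu}, consider $D=d+d^*$ on $V$-valued forms, where $d$ is the flat differential and the adjoint is taken for $\langle\cdot,\cdot\rangle$. Put $\tau=\tau_M\otimes\sigma$. As $h$ is parallel, $d^*=-\tau d\tau$, so $D$ anticommutes with $\tau$. The part $D^+$ of $D$ going from $\{\tau=1\}$ to $\{\tau=-1\}$ has the symbol class of the signature operator twisted by $V^+-V^-$. In the index formula for that operator, the Chern character is multiplied by a class of $M$ with constant term $2^n$. By \eqref{eq:ch},
\[
\operatorname{ind}D^+=\pm4^n\chi(\xi).
\]

By Atiyah's $L^2$-index theorem \cite{At}, this is also the $Q$-index of the lift of $D^+$ to $\overline M$. The $L^2$-kernel of the lift of $D$ is the sum of the spaces $\mathcal H^p$ of $L^2$-harmonic $V$-valued $p$-forms. As $\tau$ exchanges $\mathcal H^p$ and $\mathcal H^{2n-p}$, only $p=n$ contributes to the index. Hence
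\begin{equation}\label{eq:ind}
4^n|\chi(\xi)|\le\dim_Q\mathcal H^n .
\end{equation}

The $L^2$ de Rham theorem holds for flat coefficients that need not be unitary \cite{Sh,Fa}. It identifies $\dim_Q\mathcal H^n$ with the dimension of the reduced $n$-th cohomology of a cellular complex. This complex is obtained from the $\ell^2$-cochain complex of $\overline M$, whose differentials are matrices over $\mathbb ZQ$, by the substitution $g\mapsto\Lambda^n\rho(g)\otimes g$.

We now use \cite[Theorem 1.1]{BJ}: if $Q$ is sofic and $r:Q\to\GL(k,\C)$ is any representation, then the substitution $g\mapsto r(g)\otimes g$ multiplies the von Neumann rank of every matrix over $\C Q$ by $k$. Applied to the two differentials adjacent to degree $n$, it gives
\[
\dim_Q\mathcal H^n=\binom{2n}{n}\,b_n^{(2)}(\overline M).
\]
Together with \eqref{eq:ind}, this proves the theorem. \qed

\section{The proof of Theorem \ref{thm:nef}}

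We may assume $\chi(\xi)\ne0$. We may also pass to finite covers, since this multiplies both sides by the degree and preserves nefness. The proof has three parts. We replace $\xi$ by a variation of Hodge structure of weight one, with Hodge bundle $E$. We then show that the Gauss--Manin connection defines a quadratic map $E\to\Omega^1_M$ that is generically finite of degree $2^n$. Finally, we compare top Chern classes by degenerating the graph of this map.

\subsection*{Reduction to weight one}

The first lemma concerns flat bundles over any manifold, and will be used again in Section 5.

\begin{lemma}\label{lem:Sp}
Let $W$ be a real vector space and $L\subset\GL(W)$ the identity component of a reductive real algebraic group. Suppose that each irreducible summand of $W_\C$ has an invariant nondegenerate Hermitian form. If some flat bundle with holonomy in $L$ has nonzero real Euler class, then $W=\bigoplus W_i$ for symplectic spaces $W_i$, and $L=\prod\Sp(W_i)$.
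\end{lemma}

\begin{proof}
We first show that $W$ has no nonconstant invariant polynomial. Let $K\subset L$ be maximal compact, $\mathfrak l=\mathfrak k\oplus\mathfrak p$ the Cartan decomposition, and $L_u\subset\GL(W_\C)$ the compact connected group with Lie algebra $\mathfrak k\oplus i\mathfrak p$. The Euler class of the flat bundle is represented by a pullback of the invariant Euler form of $L\times_KW\to L/K$, so this form is nonzero. At the base point it agrees up to sign with the Euler form of $L_u\times_KW\to L_u/K$. A nonzero invariant form on a compact symmetric space is not exact. Hence every section of the latter bundle has a zero.

For $u\in W_\C$, the map $g\mapsto\operatorname{Im}(g^{-1}u)$ defines such a section. Thus $W_\C=L_uW$. A real invariant polynomial therefore takes only real values on $W_\C$, and must be constant.

Let $U$ be an irreducible summand of $W$. If $U_\C$ were reducible, $U$ would be the realification of a summand of $W_\C$, whose Hermitian form would give an invariant quadratic form. So $U_\C$ is irreducible. On $U$, the real part of its Hermitian form must vanish, and the imaginary part is an invariant symplectic form.

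Let $\lambda\neq0$ be the highest weight of $U_\C$, and let $v_\pm$ be unit vectors of weights $\pm\lambda$ for an $L_u$-invariant inner product. If $2\lambda$ is not a root, then $u=v_++v_-$ satisfies $\langle Xu,u\rangle=0$ for all $X\in\mathfrak l_\C$. By the Kempf--Ness theorem \cite{KN} the complex orbit of $u$ is then closed, and an invariant polynomial separates it from $0$. This is impossible, so $2\lambda$ is a root. The only roots that are twice a weight are the long roots of factors of type $C_m$, $m\ge1$. Hence $\mathfrak l$ acts on $U$ through a single simple ideal, which maps isomorphically onto $\mathfrak{sp}(U)$.

If two summands belonged to the same ideal, they would be isomorphic, and the symplectic pairing between them would be an invariant polynomial. So distinct summands belong to distinct ideals, and the lemma follows.
\end{proof}

The next lemma is the real form of Simpson's deformation theorem.

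\begin{lemma}\label{lem:VHS}
As a real vector bundle, $\xi$ is isomorphic to a semisimple flat bundle whose complexification underlies a polarized complex variation of Hodge structure.
\end{lemma}

\begin{proof}
Semisimplification does not change the underlying bundle, so we assume that the holonomy is semisimple. By \cite{Co88,Si92}, it corresponds to a polystable Higgs bundle $(\mathcal E,\theta)$ with vanishing Chern classes. The real structure gives a nondegenerate holomorphic symmetric form $B$ on $\mathcal E$ for which $\theta$ is symmetric, and $\xi$ is a maximal $B$-positive real subbundle of $\mathcal E$.

Let $0<t\le1$. The harmonic metrics of $(\mathcal E,t\theta)$ form a symmetric space of nonpositive curvature, on which $B$-duality acts as an isometric involution. A fixed metric defines, together with $B$, a parallel real structure. So $(\mathcal E,t\theta)$ corresponds to a semisimple real representation $\rho_t$. Its bundle is again a maximal $B$-positive subbundle of $\mathcal E$, hence is isomorphic to $\xi$.

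As $t\to0$, the characters of $\rho_t$ converge to the character of a polarized complex variation of Hodge structure \cite{Si92,Si94}. Conjugate each $\rho_t$ in $\GL(2n,\R)$ so as to minimize $\sum_s\|\rho_t(s)\|^2$, where $s$ runs over a fixed finite symmetric generating set. Such minimal representations are semisimple and are also minimal under conjugation by $\GL(2n,\C)$. They form a closed set that maps properly to the complex character variety \cite{RS}. A subsequence therefore converges to a real semisimple representation with the limit character. Nearby representations define isomorphic bundles, which finishes the proof.
\end{proof}

Give $\xi$ this new flat structure, and let $(\cW,\nabla)$ be its complexification. It is algebraic, by GAGA. Every irreducible summand of $\cW$ underlies a polarized complex variation, whose Hodge grading is unique up to a shift \cite[1.13]{De}. In particular, every such summand has a parallel nondegenerate Hermitian form. After passing to a finite cover, Lemma \ref{lem:Sp} applies to the identity component of the real Zariski closure of the holonomy. Thus $\cW=\bigoplus\cW_i$, where $\cW_i$ has rank $2n_i$ and a parallel real symplectic form $\omega_i$. From now on $W_i$ denotes a complex fibre of $\cW_i$. The holonomy is Zariski dense in $G=\prod\Sp(W_i)$.

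Index the Hodge decomposition $\cW_i=\bigoplus_pH_i^p$ so that the set of indices is centred at $0$. By uniqueness, $\overline{H_i^p}=H_i^{-p}$, and $\omega_i$ pairs $H_i^p$ with $H_i^{-p}$ only. By Schur's lemma, the polarization is a real multiple of $\sqrt{-1}\,\omega_i(v,\bar w)$. Its sign alternates with $p$, and it takes opposite values on $v$ and $\bar v$. Hence every $2p$ is odd. Put $E_i=\bigoplus_{p>0}H_i^p$ and $E=\bigoplus E_i$. Then $E$ is a holomorphic subbundle, Lagrangian for $\omega=\bigoplus\omega_i$, and $\cW=E\oplus\overline E$. The map $\xi\to\cW/E\cong E^*$ is an isomorphism of real bundles, so
\begin{equation}\label{eq:cn}
|\chi(\xi)|=|c_n(E)|,
\end{equation}
where top-degree classes are identified with their integrals.

Write $\nabla$ in blocks with respect to $E\oplus\overline E$, and let $\beta$ (from $E$ to $\overline E$) and $\beta'$ (from $\overline E$ to $E$) be the off-diagonal blocks. By flatness, the induced connection on $E$ has curvature $-\beta'\wedge\beta$. By Griffiths transversality, $\beta$ vanishes on $H_i^p$ for $p\ge\frac32$. If one of these bundles were nonzero, the curvature matrix would have a zero column, and $c_n(E)$ would vanish. Therefore $E_i=H_i^{1/2}$, and the variation has weight one.

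It follows that $E$, with its Hodge metric, is Griffiths semipositive and hence nef. Moreover, $E_i$ is pulled back by an equivariant holomorphic period map from $\widetilde M$ to a Siegel space. For a set $I$ of indices, write $W_I$, $\cW_I$, $E_I$, $G_I$ and $\varphi_I$ for the corresponding sums, product group and period map, and put $n_I=\sum_{i\in I}n_i$. The top Chern form of $E_I$ is pulled back by $\varphi_I$, and its class divides $c_n(E)\ne0$. Hence
\begin{equation}\label{eq:rank}
\operatorname{rank}d\varphi_I\ge n_I\quad\text{at a general point.}
\end{equation}

\subsection*{The quadratic map}

For $v\in E_x$, choose a local holomorphic section $s$ of $E$ with $s(x)=v$, and put
\[
q(v)=\omega(\nabla s,s)(x)\in\Omega^1_{M,x}.
\]
Since $E$ is isotropic, this does not depend on $s$. So $q:E\to\Omega^1_M$ is a morphism that is homogeneous quadratic on each fibre.

\begin{lemma}\label{lem:bpf}
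For general $x\in M$, the only zero of $q$ in $E_x$ is $0$.
\end{lemma}

The proof adapts the differential approach to Ax--Schanuel theorems of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}.

\begin{proof}
For an irreducible closed subvariety $Y\subset M$, let $H_Y\subset G$ be the identity component of the Zariski closure of the holonomy of $Y_{\rm reg}$. We first recall a standard fact (compare \cite{Ko}): if $Y$ passes through a very general point of $M$, then $H_Y$ is normal in $G$.

Indeed, the irreducible subvarieties of $M$ form countably many algebraic families. After stratifying the bases, we may assume that in each family the smooth loci form a topological fibre bundle $\mathcal Y\to T$, with $\mathcal Y$ and $T$ smooth and connected. A very general point lies only on members of families that dominate $M$. For such a family, the image of $\pi_1(\mathcal Y)$ has finite index in $\pi_1(M)$ and normalizes the image of $\pi_1(Y_{\rm reg})$. Normality follows by Zariski density. In particular, $H_Y$ is then a product of some of the factors $\Sp(W_i)$.

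Suppose that the lemma fails. Then $\{q=0\}\subset E$ has an irreducible component $Z$ that dominates $M$ and is not the zero section. It is a cone, so $\dim Z\ge n+1$. Let $I$ be the smallest set of indices with $Z\subset E_I$. Choose a very general point $z\in Z$, lying over $x\in M$. Then $Z$ is smooth at $z$, all components $z_i$ with $i\in I$ are nonzero, and $\varphi_I$ has maximal rank at $x$. The fact above applies to all subvarieties through $x$.

A flat trivialization near $x$ defines a map $\delta:Z\to W_I$, which has constant rank near $z$. By the definition of $q$, the pullback by $\delta$ of the $1$-form $\omega(dv,v)$ vanishes. Differentiating gives $\delta^*\omega=0$, so $\operatorname{rank}d\delta\le n_I$. The fibre of $\delta$ through $z$ thus projects isomorphically onto a small connected submanifold $A\ni x$ of $M$, with
\begin{equation}\label{eq:A}
\dim A\ge n+1-n_I .
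\end{equation}
Let $Y$ be the Zariski closure of $A$. We claim that $H_Y$ acts trivially on $W_I$.

Let $P\to M$ be the principal $G_I$-bundle of frames $g=(g_i)_{i\in I}$, where $g_i$ is a symplectic isomorphism from $W_i$ to a fibre of $\cW_i$. Let $\Theta=g^{-1}\nabla g$ be its connection form. The flat trivialization lifts $A$ to a horizontal submanifold $\hat A\subset P$, and $gv_0\in Z$ for all $g\in\hat A$, where $v_0=\delta(z)$. Let $S$ be the Zariski closure of $\hat A$. It is irreducible, it dominates $Y$, and $gv_0\in Z$ for all $g\in S$. Let $S^\circ\subset S$ be a smooth dense Zariski open subset that maps to $Y_{\rm reg}$ and on which the restriction of $\Theta$ has constant rank.

The assignment $g\mapsto\Theta(T_gS^\circ)$ is a morphism from $S^\circ$ to a Grassmannian. In the flat trivialization, $\Theta=\Phi^{-1}d\Phi$, where $\Phi$ is the projection to $G_I$. Locally, $\Phi|_{S^\circ}$ is a submersion onto a submanifold, so $\Theta(T_gS^\circ)$ locally depends only on $\Phi(g)$. The morphism is therefore constant on a nonempty open subset of $\hat A$, which is Zariski dense in $S$. Hence $\Theta(T_gS^\circ)=\fh$ is independent of $g\in S^\circ$. The equation $d\Theta=-\Theta\wedge\Theta$ shows that $\fh$ is a Lie subalgebra.

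Since $g\mapsto gv_0$ maps $S^\circ$ into $\{q=0\}$, we have $\omega(\Theta v_0,v_0)=0$ on $S^\circ$. That is,
\begin{equation}\label{eq:iso}
\omega(Xv_0,v_0)=0\quad\text{for all }X\in\fh .
\end{equation}
In the tautological frame, the pullback of $\nabla$ to $S^\circ$ has connection form $\Theta$. Its holonomy thus lies in the connected Lie subgroup with Lie algebra $\fh$. Also, the image of $\pi_1(S^\circ)$ has finite index in $\pi_1(Y_{\rm reg})$. Suppose that $H_Y\supset\Sp(W_j)$ for some $j\in I$. Then $\fh$ is normalized by $\Sp(W_j)$ and projects nontrivially to $\mathfrak{sp}(W_j)$, so $\fh\supset\mathfrak{sp}(W_j)$. This contradicts \eqref{eq:iso}, because the $j$-th component of $v_0$ is nonzero. The claim follows.

So $\cW_I$ has trivial holonomy on a finite cover of a resolution of $Y$. On this compact manifold $\varphi_I$ is a holomorphic map to a bounded domain, and is constant. Hence $A$ lies in a fibre of $\varphi_I$. By \eqref{eq:rank}, $\dim A\le n-n_I$, which contradicts \eqref{eq:A}.
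\end{proof}

\subsection*{Comparison of top Chern classes}

\begin{lemma}\label{lem:cone}
Let $E,F$ be nef bundles of rank $n$ on a smooth projective variety $M$ of dimension $n$. Let $q:E\to F$ be a morphism that is homogeneous quadratic on each fibre and has no nontrivial zero in the general fibre. Then $c_n(F)\ge2^nc_n(E)$.
\end{lemma}

\begin{proof}
We use a variant of MacPherson's graph construction. Let $p:\mathcal T\to M$ be the total space of $E\oplus F$. The pullback $p^*:A_0(M)\to A_{2n}(\mathcal T)$ on Chow groups is an isomorphism. Write $e(C)$ for the degree of the preimage of a $2n$-cycle $C$. If $C$ is an irreducible cone, then $e(C)\ge0$, because $E\oplus F$ is nef. This is the positivity theorem of Fulton and Lazarsfeld \cite{FL}, in the nef version of \cite{DPS}.

Let $\mathcal C\subset\mathcal T\times\mathbb A^1$ be the closure of $\{(v,w,t):t\ne0,\ q(v)=tw\}$. Its fibres $\mathcal C_1$ and $\mathcal C_0$ are rationally equivalent $2n$-cycles in $\mathcal T$. The cycle $\mathcal C_1$ is the zero scheme of the regular section $w-q(v)$ of $p^*F$, so $e(\mathcal C_1)=c_n(F)$. Likewise $e(0\oplus F)=c_n(E)$.

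The variety $\mathcal C$ is invariant under $(v,w,t)\mapsto(av,bw,a^2b^{-1}t)$ for $a,b\in\C^*$. So the components of $\mathcal C_0$ are cones. Over the open subset of $M$ where $q$ has no nontrivial zero, the equations $q(v)=tw$ define a complete intersection with no component in $\{t=0\}$, and hence they define $\mathcal C$. Over this subset, $\mathcal C_0$ is given by $q(v)=0$, and equals $2^n[0\oplus F]$ by B\'ezout's theorem. Thus $\mathcal C_0=2^n[0\oplus F]+C'$, where $C'$ is an effective sum of cones. We conclude that
\[
c_n(F)=2^nc_n(E)+e(C')\ge2^nc_n(E).\qedhere
\]
\end{proof}

By Lemma \ref{lem:bpf}, we may apply Lemma \ref{lem:cone} with $F=\Omega^1_M$. As $E$ is nef, $c_n(E)\ge0$, and \eqref{eq:cn} gives
\[
2^n|\chi(\xi)|=2^nc_n(E)\le c_n(\Omega^1_M)=(-1)^n\chi(M).
\]
This proves Theorem \ref{thm:nef}. \qed

\section{The proof of Theorem \ref{thm:sym}}

If $\chi(M)=0$, then $\chi(\xi)=0$ by Corollary \ref{cor}. Assume $\chi(M)\ne0$, so that $\chi(N_i)\ne0$ for all $i$. For a manifold $N$, let $\mathrm{MW}(N)$ be the least $c$ such that $|\chi(\eta)|\le c|\chi(N)|$ for all flat oriented bundles $\eta$ of rank $\dim N$. By \cite[Theorem 1]{BG13},
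\[
\mathrm{MW}(N\times N')=\mathrm{MW}(N)\,\mathrm{MW}(N').
\]
It therefore suffices to treat irreducible $M$, and we may pass to finite covers.

If $M$ is locally Hermitian, a finite cover is a projective variety of nonpositive holomorphic bisectional curvature. Its cotangent bundle is nef, and Theorem \ref{thm:nef} applies. If $M$ is real hyperbolic, Corollary \ref{cor} applies.

In the remaining cases, $\widetilde M$ is not Hermitian, and it has rank at least $2$ or is quaternionic or octonionic hyperbolic. Suppose that $\chi(\xi)\neq0$. After passing to a finite cover, $\pi_1(M)$ is an irreducible lattice in an algebraically simply connected semisimple Lie group $G$ with symmetric space $\widetilde M$ and no compact factors. We use the superrigidity theorems of Margulis and Corlette in the form given in \cite[Chapter 16]{WM}. They provide a continuous representation $\phi:G\to\GL(2n,\R)$ and a compact connected group $C\subset\GL(2n,\R)$ centralizing $\phi(G)$, such that the holonomy of a finite cover lies in $L=\phi(G)C$.

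Since $\chi(M)\neq0$, the Cartan involution of $G$ is inner. Every irreducible finite-dimensional complex representation of $G$, and hence of $L$, therefore has an invariant nondegenerate Hermitian form. By Lemma \ref{lem:Sp}, $L=\prod\Sp(2n_j,\R)$ with $\sum n_j=n$. This group has no nontrivial compact connected normal subgroup, so $L=\phi(G)$. Hence the product of the Siegel spaces of degrees $n_j$ is a factor of $\widetilde M$, and
\[
2n=\dim\widetilde M\ge\sum n_j(n_j+1)\ge2n .
\]
Equality forces $\widetilde M$ to be a product of hyperbolic planes, which is Hermitian. This contradiction shows that $\chi(\xi)=0$. \qed

\end{document}
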